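\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EA}{\operatorname{EA}}
\newcommand{\TA}{\operatorname{TA}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\allowdisplaybreaks[1]
\title[Embeddings of affine spaces in codimension at least four]{Tame rectifiability of embeddings of affine spaces\\ in codimension at least four}
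\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic zero. We prove that every closed embedding
$$
f:\Aff^d_k\longrightarrow\Aff^n_k,\qquad n\geq d+4,
$$
is carried to a linear embedding by a tame automorphism of $\Aff^n_k$. This solves the embedding problem for affine spaces in all codimensions at least four. The classical theorem of Craighero, Jelonek, Kaliman, Nori and Srinivas requires $n\geq2d+2$. Codimensions two and three are not settled here.

We also prove the same statement over $k[\lambda]$ and over every discrete valuation ring containing $\QQ$.
\end{abstract}

\maketitle

\section{Statement and conventions}

Throughout, $k$ is a field of characteristic zero, and all rings are commutative $\QQ$-algebras. An \emph{embedding} $f:\Aff^d_R\to\Aff^n_R$ is a tuple $(f_1,\ldots,f_n)$ that generates the $R$-algebra $R[x]=R[x_1,\ldots,x_d]$. The standard embedding is
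$$
\iota(x)=(x_1,\ldots,x_d,0,\ldots,0).
$$
An automorphism of $\Aff^n_R$ is \emph{elementary} if it adds to one coordinate $y_i$ a polynomial in the others. These automorphisms generate a group $\EA_n(R)$, and together with $\GL_n(R)$ they generate the \emph{tame group} $\TA_n(R)$. The embedding $f$ is \emph{rectifiable} if $f=\gamma\iota$ for an automorphism $\gamma$, and \emph{tamely rectifiable} if $\gamma$ can be chosen tame.

\smallskip
The embedding problem asks whether every embedding $\Aff^d_k\to\Aff^n_k$ is rectifiable; see \cite{Kraft}, and \cite{WW} for a recent account. Abhyankar and Moh \cite{AM} and Suzuki \cite{Suzuki} proved this for lines in the plane. By work of Craighero \cite{Craighero}, Jelonek \cite{Jelonek}, Kaliman \cite{Kaliman}, and Nori and Srinivas \cite{Srinivas}, it is true for $n\geq2d+2$. In that range a smooth affine variety of dimension $d$ has only one embedding up to automorphisms. For $n=2d+1$ and $k=\mathbb C$, Feller and Stampfli \cite{FS} obtained uniqueness up to holomorphic automorphisms.

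\smallskip
Two negative results appeared recently. For arbitrary smooth varieties the bound $2d+2$ cannot be lowered \cite{Zero}. For affine spaces, non-rectifiable embeddings of codimension one are constructed in \cite{OpenAI} for every $n\geq4$. We show that for affine spaces a fixed codimension suffices, however large $d$ is.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero and let $n\geq d+4$. Every embedding $\Aff^d_k\to\Aff^n_k$ is tamely rectifiable.
\end{theorem}

The proof is an induction on $d$ with three ingredients. First, some tame coordinate of $\Aff^n$ restricts to a tame coordinate of $\Aff^d$ (Proposition~\ref{prop:common}). Thus $f$ becomes a family of embeddings $\Aff^{d-1}\to\Aff^{n-1}$ over a line. Second, a family over a discrete valuation ring is tamely rectifiable as soon as its two fibres are (Proposition~\ref{prop:dvr}). Third, local tame rectifications over a line can be patched (Proposition~\ref{prop:patch}).

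The first ingredient is an algebraic counterpart of the straightening arguments of Zeeman \cite{Zeeman} and Hudson \cite{Hudson} in piecewise linear topology. The third follows the patching method of Quillen \cite{Quillen} and Suslin \cite{Suslin77}, which Berson, van den Essen and Wright \cite{BEW} applied to stable tameness.

We use two known theorems. Finitely generated projective modules over a polynomial ring over a principal ideal domain are free \cite{Quillen,Suslin76}. For $r\geq3$, the group $\operatorname{SL}_r$ of a polynomial ring over a field is generated by elementary matrices \cite{Suslin77}.

\medskip
Maps are composed as point maps, so $(\alpha\beta)(y)=\alpha(\beta(y))$. Suppose that $R$ is local and $n>d$. Every tame automorphism is then an element of $\EA_n(R)$ times a matrix $\diag(1,\ldots,1,u)$, and therefore $\TA_n(R)\iota=\EA_n(R)\iota$.

A \emph{shear} is an automorphism
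\[
 y\longmapsto y+q(y)w,\qquad \partial_wq=0,
\]
where $w$ is a column of an invertible matrix over $R$. It is \emph{rational} if $w\in\QQ^n$. Rational shears belong to $\EA_n(R)$, since $\GL_n(\QQ)$ normalizes this group. The conjugate of a shear by an affine map is a shear. Moving translations to one end therefore shows that a product of shears which fixes the origin is a product of shears, in the same directions, each fixing the origin.

The next lemma is standard; compare \cite{Anick,Andersen}.

\begin{lemma}\label{lem:split}
Let $n\geq2$.
\begin{enumerate}
\item A shear in the direction $w$ is a product of shears $y+r\ell(y)^mw$, where $r\in R$, the form $\ell$ is a row of an invertible matrix, and $\ell(w)=0$. If $w$ is rational, the forms $\ell$ can be chosen rational.
\item A polynomial vector field of divergence zero is a sum of fields $q\,\partial_w$ with $w\in\QQ^n$ and $\partial_wq=0$.
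\end{enumerate}
\end{lemma}

\begin{proof}
The $m$-th powers of rational linear forms span the forms of degree $m$. This gives (1). Integration with respect to $y_n$ writes a field of divergence zero as a sum of Hamiltonian fields $\Phi_{y_n}\partial_i-\Phi_{y_i}\partial_n$ with $i<n$. Each $\Phi$ is a sum of terms $r\ell(y_i,y_n)^m$ with $r$ independent of $y_i,y_n$. This gives (2).
\end{proof}

\section{Patching by a commutator}

To keep the patched automorphism tame we write a shear as a commutator involving an auxiliary coordinate. This device goes back to Smith \cite{Smith}, who adjoins a new variable. We first split the shear into pieces for which the auxiliary coordinate is already available, as Miasnikov and Shestakov \cite{MS} do for the Anick automorphism.

For a ring $S$ and a variable $z$, let $H_a\subset\EA_n(S[z])$ be generated by the rational shears whose polynomial $q$ is divisible by $z^a$.

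\begin{lemma}\label{lem:comm}
Let $n\geq5$ and $\gamma\in\EA_n(S)$. Then $\gamma H_m\gamma^{-1}\subset H_1$ for all large $m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}(1), it suffices to prove $\varepsilon\theta\varepsilon^{-1}\in H_a$ for
\[
 \varepsilon=y+r\mu(y)^jv,\qquad \theta=y+z^{2a}r'\ell(y)^iw,
\]
where $\mu,\ell,v,w$ are rational and $\mu(v)=\ell(w)=0$. Since $n-2\geq3$, there is a rational vector $w'\in\ker\ell\cap\ker\mu$ outside the span of $v,w$. Choose a rational form $\ell'$ with $\ell'(w')=1$ and $\ell'(v)=\ell'(w)=0$. Then
\[
 \theta=\beta\alpha\beta^{-1}\alpha^{-1},\qquad
 \alpha=y+z^ar'\ell(y)^iw',\qquad \beta=y+z^a\ell'(y)w.
\]
The map $\varepsilon$ commutes with translations along $w'$ and preserves $\ell'$. Hence
\begin{align*}
 \varepsilon\alpha\varepsilon^{-1}&=y+z^ar'\ell(\varepsilon^{-1}y)^iw',\\
 \beta^{-1}\varepsilon\beta\varepsilon^{-1}&=y+r\bigl((\mu(y)+z^a\mu(w)\ell'(y))^j-\mu(y)^j\bigr)v.
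\end{align*}
Both maps are generators of $H_a$.
\end{proof}

\begin{proposition}\label{prop:patch}
Let $R=k[\lambda]$, $n\geq5$ and $n>d$. If an embedding $f:\Aff^d_R\to\Aff^n_R$ is tamely rectifiable over $R_{\mathfrak m}$ for every maximal ideal $\mathfrak m$, then $f\in\EA_n(R)\iota$.
\end{proposition}

\begin{proof}
After a translation, $f(0)=0$. Put $f_s(x)=s^{-1}f(sx)$, a polynomial map over $R[s]$. The set
\[
 \fa=\{a\in R:\ f_{s+au}\in\EA_n(R[s,u])f_s\}
\]
is an ideal, as the substitutions $s\mapsto s+a'u$ and $u\mapsto ru$ show.

Given $\mathfrak m$, write $f=\gamma\iota$ with $\gamma\in\EA_n(R_b)$ and $b\notin\mathfrak m$. Then $\gamma$ is a product of elementary maps fixing the origin. Thus $\gamma_s(y)=s^{-1}\gamma(sy)$ lies in $\EA_n(R_b[s])$, and $f_s=\gamma_s\iota$. Comparing the factors one at a time writes $\gamma_{s+zu}\gamma_s^{-1}$ as a product of $\EA_n(R_b[s])$-conjugates of elementary maps whose added polynomials are divisible by $z$. By Lemma~\ref{lem:comm} for $S=R_b[s,u]$, we have $\gamma_{s+z^mu}\gamma_s^{-1}\in H_1$ for some $m$. The substitution $z=b^N$, with $N$ large, clears the denominators in all its factors. Therefore $b^{mN}\in\fa$.

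It follows that $\fa=R$, so $f=f_1\in\EA_n(R)f_0$. Finally, $f_0$ is a left invertible matrix over a Euclidean ring, and row operations carry it to $\iota$.
\end{proof}

\section{General position in the source}\label{sec:gp}

In this section $f:\Aff^d_k\to\Aff^n_k$ is an embedding with $d\geq3$ and $n\geq d+4$. Points are geometric points. Make a general linear change of the target coordinates and put
\[
 g=(f_1,\ldots,f_{n-2}),\qquad \cK_p=\ker dg_p.
\]
Then $g$ is finite. Each secant or tangent vector of $f$ imposes $n-2$ linear conditions on the projection. Hence the sets
\[
 D=\{(p,p'):p\neq p',\ g(p)=g(p')\},\qquad
 \cK^\circ=\{(p,v):0\neq v\in\cK_p\}
\]
have dimension at most $2d-(n-2)\leq d-2$. Let $\fc$ be the conductor, that is, the largest ideal of $k[x]$ contained in $k[g]$. Its zero set $Z$ consists of the points whose $g$-fibre is not a single reduced point. Thus $\dim Z\leq d-2$.

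\begin{lemma}\label{lem:gp}
After a tame change of the source coordinates, the projection $\pi=(x_1,\ldots,x_{d-1})$ has the following properties.
\begin{enumerate}
\item It is finite on $Z$.
\item There is no infinite sequence of points with $p_i\neq p_{i+1}$, $g(p_{2i-1})=g(p_{2i})$ and $\pi(p_{2i})=\pi(p_{2i+1})$ for all $i\geq1$.
\item Let $W\subset Z$ be closed and of pure dimension. Let $q$ be a general point of a component of $\pi(W)$, with preimages $p_1,\ldots,p_m$ in $W$. Then the natural map
\[
 T_q\pi(W)\oplus\cK_{p_1}\oplus\cdots\oplus\cK_{p_m}\longrightarrow T_q\Aff^{d-1}
\]
is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove a transversality statement of the type in \cite[Theorem~1.15]{AFKKZ}. Let $S$ be a finite product of copies of $k$, $k[\epsilon]/(\epsilon^2)$ or $k[s,\epsilon]/(s^{d+1},\epsilon^2)$. Let $E\subset S^d$ be the open variety of closed embeddings $\operatorname{Spec}S\to\Aff^d$.

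At each point of $E$, the fields of divergence zero span the tangent space $S^d$. Indeed, extend a tangent vector to a field $\xi$ on $\Aff^d$. Since $d\geq3$, at each point of the subscheme there are formal coordinates $z_1,\ldots,z_d$ with $z_1$ vanishing on the subscheme. Adding a suitable multiple of $z_1\partial/\partial z_1$ makes the divergence of $\xi$ zero. The resulting formal fields are sums of Hamiltonian fields, and their Hamiltonians can be approximated simultaneously by polynomials.

By Lemma~\ref{lem:split}(2) and quasi-compactness, finitely many shear fields span all tangent spaces of $E$. Let $\beta_\tau$, $\tau\in\Aff^M$, be the product of their flows. Consider the tame automorphisms
\[
 \alpha=L\beta_{\tau_N}\cdots\beta_{\tau_1},\qquad L\in\GL_d.
\]
For each $e\in E$, the map $\tau\mapsto\beta_\tau e$ is smooth outside a proper closed set. Hence $(L,\tau_1,\ldots,\tau_N)\mapsto\alpha e$ is smooth outside a set of codimension at least $N$. Let $U,U'\subset E$ be constructible, with $\dim U<\operatorname{codim}U'$ and $\dim U<N$. The set of pairs $(\alpha,e)$ with $e\in U$ and $\alpha e\in U'$ then has smaller dimension than the parameter space. So $\alpha U\cap U'=\varnothing$ for general $\alpha$. One family serves for finitely many triples $(S,U,U')$. We take the components of a general $\alpha$ as the new coordinates. Property (1) holds because $L$ is general.

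(2) Consider the bipartite graph whose vertices are the fibres of $g$ and of $\pi$, and whose edges are the points. A sequence as in (2) is a walk without backtracking. Either its first $2d$ edges are distinct, or it contains a cycle with $2m\leq2d$ edges. In the first case, take for $U$ the tuples of distinct points in $D^d$. Then $\dim U\leq d(d-2)$, whereas the equations involving $\pi$ have codimension $(d-1)^2$. In the second case the two numbers are $m(d-2)$ and $m(d-1)$. Both cases are excluded for general $\alpha$.

(3) Fix a finite partition of $\cK^\circ$ into smooth strata, and suppose that (3) fails. Over a smooth connected \'etale cover $T$ of an open part of the component, the points $p_i$ become sections and the spaces $\cK_{p_i}$ become trivial bundles. A minimal relation among their basis vectors modulo $T_q\pi(W)$ involves at most $d$ vectors. After discarding indices and shrinking $T$, we obtain nowhere zero sections $\kappa_i$ of $\cK_{p_i}$, $1\leq i\leq m\leq d$, such that
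\[
 \eta=\pi(\kappa_1)+\cdots+\pi(\kappa_m)
\]
is a vector field on $T$. We may assume that each $(p_i,\kappa_i)$ takes values in one stratum, and that each $g\circ p_i$ is an immersion.

If $\eta$ vanishes at a point, use $S=(k[\epsilon]/(\epsilon^2))^m$. The set $(\cK^\circ)^m$ has dimension at most $m(d-2)$. The equations $\pi(p_1)=\cdots=\pi(p_m)$ and $\sum\pi(\kappa_i)=0$ have codimension $m(d-1)$, so this case is excluded.

Otherwise restrict the sections to a formal integral curve of $\eta$, with parameter $s$. The vectors $p_i'(0)$ and $\kappa_i(0)$ are independent, because $dg$ kills only the second. Thus the maps $p_i(s)+\epsilon\kappa_i(s)$ embed $m$ copies of $\operatorname{Spec}k[s,\epsilon]/(s^{d+1},\epsilon^2)$. The embeddings arising from arcs in the strata form a set of dimension at most $m(d+1)(d-2)$. Ours also satisfies
\[
 \pi(p_1)\equiv\cdots\equiv\pi(p_m)\pmod{s^{d+1}},\qquad
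 \sum\pi(\kappa_i)\equiv\pi(p_1)'\pmod{s^d}.
\]
These linear equations have codimension $m(d+1)(d-1)-(d-1)$, which is larger. This case is excluded as well. The finitely many sets $U,U'$ used here do not depend on $W$.
\end{proof}

\section{A common coordinate}

\begin{proposition}\label{prop:common}
Let $f:\Aff^d_k\to\Aff^n_k$ be an embedding, with $d\geq1$ and $n\geq d+4$. There are $\alpha\in\TA_d(k)$ and $\gamma\in\TA_n(k)$ such that the last component of $\gamma f\alpha$ is $x_d$.
\end{proposition}

If $d\leq2$, then $n-1\geq2d+1$. A general linear projection of $f$ to $\Aff^{n-1}$ is then an embedding, and an elementary map replaces $f_n$ by $x_d$. We therefore assume $d\geq3$ and use the coordinates of Section~\ref{sec:gp}. Put
\[
 B=k[x],\quad C=k[x_1,\ldots,x_{d-1}],\quad P=k[y_1,\ldots,y_{n-2}],\quad \cO=P[u,v],
\]
where $u=y_{n-1}$ and $v=y_n$. The surjection $f^*:\cO\to B$ makes $B$ a finite $P$-algebra.

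Write $\{\Phi,\Psi\}=\Phi_u\Psi_v-\Phi_v\Psi_u$. A \emph{ridge polynomial} is an element of $P[\ell]$ for some rational linear form $\ell$ in $u,v$. For such a $\Phi$, the automorphism $\exp\{\Phi,\cdot\}$ of $\cO$ comes from a shear. Let $G$ be the group generated by these automorphisms. An \emph{error} is an element
\[
 f^*(\eta(v))-x_d-c,\qquad \eta\in G,\quad c\in C.
\]
The set of errors is stable under adding elements of $C$ and of $f^*P$.

\begin{lemma}\label{lem:error}
Every ideal of $B$ whose zero set lies in $Z$ contains an error.
\end{lemma}

The proof occupies the next three subsections. We correct an error on the components of largest dimension, assuming that it already vanishes to high order on a smaller set. That smaller set must be chosen independently of the error.

\subsection{The induction on dimension}
We use induction on the dimension $r$ of the zero set, starting with the unit ideal. Let $W$ be the union of the $r$-dimensional components, and let $I$ be its radical ideal. Call an ideal $\fn$ \emph{thin} if its zero set lies in $Z$ and has dimension less than $r$. Call an ideal $\fa$ \emph{attainable} if $\fa\cap\fn$ contains an error for every thin $\fn$. By induction, $B$ is attainable. The given ideal contains $I^N\cap\fn$ for some $N$ and some thin $\fn$, so it suffices to show that every $I^N$ is attainable.

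An element of $B$, $C$ or $P$ is \emph{regular} if it vanishes identically on no component of $W$. Let $R$ be $C$ or $P$. Since $Z$ is finite over $R$, a finite $R$-module supported in dimension less than $r$ is killed by a regular element of $R$. In particular, every thin ideal contains the image of a regular element of $R$.

Let $\fa'\subset\fa$ be ideals with zero sets in $W$, and let $\fa$ be attainable. Then
\begin{equation}\label{eq:AR}
 \fn\cap(b\fa+\fa')\ \text{ contains an error for every thin $\fn$ and every regular $b$.}
\end{equation}
Indeed, the ideal $b^NB+\fa'$ is thin. By the Artin--Rees lemma, its intersection with $\fa$ lies in $b\fa+\fa'$ for large $N$. We obtain the following criterion:
\begin{equation}\label{eq:linear}
 \text{if the cokernel of $R\cap\fa\to\fa/\fa'$ is supported in dimension $<r$, then $\fa'$ is attainable.}
\end{equation}
Here $R\cap\fa$ denotes the preimage of $\fa$ in $R$. To prove it, choose regular elements $b_0\in R\cap\fn$ and $b_1\in R$, the latter killing the cokernel. An error given by \eqref{eq:AR} for $b=b_0b_1$ is congruent modulo $\fa'$ to an element of $b_0R$. Subtracting that element leaves an error in $\fa'\cap\fn$.

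\subsection{Values and first derivatives}
We show that $I(W')$ is attainable for every union $W'$ of components of $W$, by induction on their number.

There is a component $W_0\subset W'$ whose geometric generic point is the only point of $W'$ in its $g$-fibre, or the only one in its $\pi$-fibre. Otherwise each generic point of $W'$ would have a partner in $W'$ for each of the two maps. By finiteness these partners are again generic, and we would obtain a sequence forbidden by Lemma~\ref{lem:gp}(2).

Let $R$ be $P$ or $C$ accordingly, and let $W''$ be the union of the other components of $W'$. Then $W_0$ maps birationally onto its image in $\operatorname{Spec}R$, and this image is not contained in that of $W''$. So \eqref{eq:linear} applies to $I(W')\subset I(W'')$. We conclude that $I$ is attainable.

Put
\[
 \widetilde I=(f^*)^{-1}(I),\qquad \fp=P\cap\widetilde I,\qquad J=I^2+\fp B.
\]
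At a general point $p\in W$, the map $W\to g(W)$ is \'etale. The fibre of $I/J$ at $p$ is the conormal space of $W$ modulo the pullback of the conormal space of $g(W)$, and this quotient is the dual of $\cK_p$. Over a general point $q\in\pi(W)$, the map $C\cap I\to I/J$ is therefore dual to
\[
 \cK_{p_1}\oplus\cdots\oplus\cK_{p_m}\longrightarrow T_q\Aff^{d-1}/T_q\pi(W).
\]
By Lemma~\ref{lem:gp}(3) and \eqref{eq:linear}, the ideal $J$ is attainable.

\subsection{Higher derivatives}
Filter $\cO$ by the ideals
\[
 F^s=\sum_{2i+j\geq s}\fp^i\widetilde I^{\,j}.
\]
Then $f^*F^2=J$ and $f^*F^{2N}\subset I^N$, and every $P$-derivation maps $F^s$ into $F^{s-1}$. Let $s\geq2$, and suppose that $f^*F^s$ is attainable. We show that $f^*F^{s+1}$ is attainable. Two observations are needed.

\emph{(i) There is a regular $b_1\in P$ such that every element of $b_1F^{s+1}$ is congruent modulo $F^{s+2}$ to a sum of ridge polynomials lying in $F^{s+1}$.}

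The $P$-module $F^{s+1}/F^{s+2}$ is finite, so we may invert all regular elements of $P$. Then $P/\fp$ is a product of fields, and $\widetilde I$ defines finitely many reduced points in the planes over these fields. The differential identifies $\widetilde I/F^2$ with the free $\cO/\widetilde I$-module on $du,dv$. Choose pairwise nonproportional rational forms $\ell_0,\ldots,\ell_{s+1}$, each separating the geometric points in each of these planes. Each $P[\ell_\nu]$ maps onto $\cO/\widetilde I$, and contains an element $\chi_\nu\in\widetilde I$ whose differential is a unit times $d\ell_\nu$. For $j\leq s+1$, the powers $\ell_\nu^j$ span the binary forms of degree $j$. Hence $F^{s+1}/F^{s+2}$ is spanned by the sets $\fp^i\chi_\nu^jP[\ell_\nu]$ with $2i+j=s+1$. This proves (i).

\emph{(ii) There is a regular $b_2\in P$ with the following property. For every $w=\eta(v)$ with $\eta\in G$, and every $h\in F^s$, there is $\Phi\in F^{s+1}$ with $\{\Phi,w\}\equiv b_2^{s+1}h\pmod{F^{s+1}}$.}

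By the description of $\widetilde I/F^2$, there are a regular $b_2$ and two elements of $\widetilde I$ with differentials $b_2\,du$ and $b_2\,dv$ modulo $\widetilde I$. Put $\partial=\{\cdot,w\}$. Since $w_u$ and $w_v$ generate the unit ideal, a combination $\chi\in\widetilde I$ of these two elements satisfies $\partial\chi\equiv b_2\pmod{\widetilde I}$. Set
\[
 \Phi=\sum_{j=0}^s\frac{(-1)^j}{(j+1)!}\,b_2^{s-j}\chi^{j+1}\partial^jh\in F^{s+1}.
\]
Modulo $F^{s+1}$, the sum $\partial\Phi$ telescopes to $b_2^{s+1}h$. This proves (ii).

\smallskip
Now let $\fn$ be thin. Choose a regular $b_0\in P\cap\fn$ and put $b=b_0b_1b_2^{s+1}$. By \eqref{eq:AR}, there is an error $f^*w-x_d-c$ in $\fn$ that is congruent modulo $f^*F^{s+1}$ to $f^*(bh)$, for some $h\in F^s$. Take $\Phi$ from (ii), and write $b_1\Phi\equiv\sum\Phi_\nu$ as in (i). Each derivation $\{\Phi_\nu,\cdot\}$ raises the filtration by at least $s-1\geq1$. Therefore $\eta'=\prod\exp\{-b_0\Phi_\nu,\cdot\}\in G$ satisfies
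\[
 \eta'(w)\equiv w-bh\pmod{F^{s+1}},\qquad \eta'(w)\equiv w\pmod{b_0}.
\]
The error $f^*(\eta'(w))-x_d-c$ lies in $f^*F^{s+1}\cap\fn$. This completes the proof of Lemma~\ref{lem:error}.

\begin{proof}[Completion of the proof of Proposition~\ref{prop:common}]
By Lemma~\ref{lem:error}, the conductor $\fc\subset f^*P$ contains an error. Hence zero is an error, that is, $f^*(\eta(v))=x_d+c$ for some $\eta\in G$ and $c\in C$. Here $\eta(v)$ and $x_d+c$ are the last components of tame automorphisms of $\Aff^n$ and $\Aff^d$.
\end{proof}

\section{A change of scale}

In Sections~5--7, $V$ is a discrete valuation ring containing $\QQ$, with uniformizer $t$, residue field $\kappa$ and fraction field $K$. We keep the assumption $n\geq d+4$.

Let $\Gamma_N$ be the group generated by the shears over $V$ with $q\in t^NV[y]$. Let $\Gamma\subset\TA_n(V)$ be generated by $\Gamma_1$ and $\GL_n(V)$. For $F,F'\in V[x]^n$ we write
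\[
 F\approx F'\quad\text{if}\quad F'\in\Gamma F.
\]
The group $\Gamma$ preserves the set of embeddings that are linear modulo $t$.

\begin{lemma}\label{lem:conductor}
Let $g$ be a tuple in $B=V[x]$ which is linear and injective modulo $t$, and let $B$ be finite over $A=V[g]$.
\begin{enumerate}
\item There is $q\in A$ with $(1-tq)B\subset A$. Moreover, $A\cap tB=tA$.
\item If $g$ has $n-1$ entries, $h,h'\in B$ are linear modulo $t$, and $h-h'\in A$, then $(g,h)\approx(g,h')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The finite $A$-module $B/A$ equals $t(B/A)$, so Nakayama's lemma gives $q$. Then $t$ acts bijectively on $B/A$, which gives $A\cap tB=tA$. In (2), the difference $h-h'$ is a linear form in $g$ plus an element of $A\cap tB$.
\end{proof}

Conjugation by a diagonal matrix with an entry $t$ does not preserve $\Gamma$. Nevertheless such a matrix can be applied to an embedding without losing rectifiability. The reason is that the rescaled direction can be changed from one shear to the next.

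\begin{lemma}\label{lem:scale}
Let $\Delta_i$ multiply the $i$-th coordinate by $t$. Suppose that $F$ and $\Delta_iF$ are embeddings over $V$, both linear modulo $t$. If $F\approx\iota$, then $\Delta_iF\approx\iota$.
\end{lemma}

\begin{proof}
For a finite map $g:\Aff^d_V\to\Aff^r_V$, take the closure of its image in $\PP^r_V$. Let $\Sigma(g)\subset\PP^{r-1}_\kappa$ be the part of its special fibre at infinity; it has dimension at most $d$. Let $e\in V^r$ be unimodular, with reduction outside $\Sigma(g)$. Then the centre of the projection along $e$ misses the closure, so the projection of $g$ is finite. If $g$ is linear and injective modulo $t$, then so is its projection.

Let $F$ be any embedding that is linear modulo $t$. Call a unimodular $e\in V^n$ \emph{admissible} if the projection of $F$ along $e$ is finite and is injective modulo $t$. In a basis ending with $e$, write $F=(g,h)$ and put
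\[
 \sigma_e(F)=(g,th).
\]
This is $F$ written in a basis of the lattice $V^n+Vt^{-1}e$, so it is well defined up to $\GL_n(V)$.

\emph{The class of $\sigma_e(F)$ does not depend on $e$.} Suppose first that $e,e'$ are part of a basis, and that the projection $g$ of $F$ along both vectors is finite and is injective modulo $t$. Choose the rest of the basis so that $F=(g,h,h')$ with $h,h'\in tB$. We must compare $(g,th,h')$ with $(g,h,th')$. Use the notation of Lemma~\ref{lem:conductor}. The matrix $\diag(t^{-1},t)$ is a product of elementary matrices with off-diagonal entries $\pm t$, $\pm1$, $\pm t^{-1}$. On $B/A$ these entries act as $\pm t$, $\pm tq$, $\pm tq^2$, which lie in $tA$. Hence shears in $\Gamma_1$ carry
\[
 (g,th,h')\quad\text{to}\quad(g,h+a,th'+a'),\qquad a,a'\in A\cap tB=tA.
\]
Two more shears remove $a$ and $a'$. For arbitrary admissible $e,e'$, a general $e''$ forms such a pair with each of them. Indeed, the sets $\Sigma$ of the two projections have dimension at most $d$ in $\PP^{n-2}_\kappa$, and $d<n-2$. We write $\sigma(F)$ for the resulting class.

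\emph{The class $\sigma(F)$ depends only on the class of $F$.} Invariance under $\GL_n(V)$ is clear. By Lemma~\ref{lem:split}(1), it remains to consider a shear $\theta=y+tr\ell(y)^mw$. Since $n-2>d$, there is a unimodular $e\in\ker\ell$ whose reduction avoids $\Sigma(F)\cup\Sigma(\theta F)$. The form $\ell$ is integral on $V^n+Vt^{-1}e$, and $w$ lies in this lattice. In a basis of it, $\theta$ is therefore still a shear in $\Gamma_1$. Thus $\sigma_e(\theta F)\approx\sigma_e(F)$.

Now let $F$ be as in the statement. Then $\sigma(F)=\sigma(\iota)$, which is the class of $\iota$. Choose $e$ admissible for $\Delta_iF$ with $e_i=1$, and put $e^*=t\Delta_i^{-1}e$. The projection of $F$ along $e^*$ and that of $\Delta_iF$ along $e$ have the same components $F_\nu-te_\nu F_i$, $\nu\neq i$. So $e^*$ is admissible for $F$. The tuple $\sigma_{e^*}(F)$ consists of these components and $tF_i$, and therefore lies in $\GL_n(V)\Delta_iF$.
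\end{proof}

\section{Moving a linear subspace}

Lemma~\ref{lem:scale} rescales only a coordinate that vanishes on the special fibre of $\Delta_iF$. The next lemma moves the special fibre into any prescribed coordinate hyperplane.

\begin{lemma}\label{lem:move}
Let $\psi$ be an automorphism of $\Aff^n_V$ with $\psi\equiv\id\pmod t$. Let $j:\Aff^d_V\to\Aff^n_V$ be a linear embedding, and let $1\leq i\leq n$ and $N\geq1$. There are $\eta\in\Gamma_N$ and a linear embedding $j'$ with zero $i$-th component such that
\[
 \psi j\approx\psi\eta j'.
\]
\end{lemma}

As in the proofs for $n\geq2d+2$ \cite{Kaliman,Srinivas}, we exchange the components one at a time. The remaining $n-1$ components no longer form an embedding, so each increment has to be placed in their conductor.

\subsection{Generic linear forms}
For a finite set $U$ of variables, put $V(U)=V[U]_{(t)}$. It suffices to prove Lemma~\ref{lem:move} over such a ring. Its conclusion is an identity involving finitely many coefficients. Since $\kappa$ is infinite, $U$ can be specialized in $V$ so that all the denominators and determinants involved remain units.

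Valuations, of any rank, are written multiplicatively. The norm of a vector is the largest norm of an entry.

\begin{lemma}\label{lem:generic}
Let $V_0$ be a discrete valuation ring with fraction field $K_0$, and let $\lambda_1,\ldots,\lambda_r$ be rows of independent variables. Let $L\supset K_0(\lambda)$ be a valued field whose valuation ring contains $V_0(\lambda)$. Let $\xi_1,\ldots,\xi_r$ be nonzero columns over an intermediate field $K_0\subset L_0\subset L$ of transcendence degree less than $r$ over $K_0$. Then $|\lambda_\nu\xi_\nu|=|\xi_\nu|$ for some $\nu$.
\end{lemma}

\begin{proof}
Normalize so that $|\xi_\nu|=1$. If the assertion fails, the residues of the variables satisfy $r$ independent linear equations over the residue field of $L_0$. That field has transcendence degree less than $r$ over the residue field of $K_0$. But the residues of the variables are algebraically independent over the latter field.
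\end{proof}

\subsection{The intermediate tuples}
Choose $e\in V^n$ such that $e_i$ is a unit and $e$ is not in the image of $j$ modulo $t$. Let $w=(w_1,\ldots,w_d)$ be new variables. On $\Aff^{d+1}$, with coordinates $p=(p',s)$, put
\[
 x=p'-sw,\qquad Y(p)=\psi(j(p')+se),\qquad F(x)=\psi(j(x)).
\]
Both $Y$ and $F$ are embeddings that are linear modulo $t$. The pair $(x,s)$ is a second coordinate system over $V_0=V(w)$.

Let $m$ exceed the degrees of $\psi$ and $\psi^{-1}$. Take a variable $\rho$ and rows of variables $\alpha_\nu,\beta_\nu$, $1\leq\nu\leq n$, of lengths $n$ and $d+1$. Over $V'=V(w,\alpha,\beta,\rho)$ define
\[
 A_\nu=\alpha_\nu F(x),\qquad R=\alpha_1F(x)+\rho s,\qquad
 G_\nu=\alpha_\nu Y(p)+\beta_\nu(ts^mp),\qquad H_\nu=\alpha_\nu Y(p).
\]
Changing one entry at a time, from left to right, we pass through the tuples
\begin{multline}\label{eq:chain}
 (A_1,\ldots,A_n)\to(R,A_2,\ldots,A_n)\to\cdots\to(R,G_2,\ldots,G_n)\\
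 \to(H_1,G_2,\ldots,G_n)\to\cdots\to(H_1,\ldots,H_n).
\end{multline}
At each step the increment is divisible by $s$.

\begin{lemma}\label{lem:needle}
Let $g$ consist of the $n-1$ unchanged entries at a step of \eqref{eq:chain}. Put $B=V'[x]$ for the first step, and $B=V'[x,s]$ for the others. Then $g$ is linear and injective modulo $t$, and $B$ is finite over $V'[g]$. Moreover, there is $b\in V'[x]$ such that
\[
 b\equiv1\pmod t,\qquad bB\subset V'[g].
\]
\end{lemma}

\begin{proof}
Each entry of $g$ has the form $\lambda_\nu E_\nu$, where the $\lambda_\nu$ are disjoint rows of variables. According to the type $A$, $R$, $G$ or $H$ of the entry, $E_\nu$ is the vector
\[
 F(x),\qquad (F(x),s),\qquad (Y(p),ts^mp)\qquad\text{or}\qquad Y(p).
\]
These vectors are defined over $V_0$. After the first step, either $g$ contains $R$ and has only entries of types $A,R,G$, or it has only entries of types $G,H$.

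\emph{Finiteness.} Consider a valuation of the fraction field of $B$ whose ring contains $V'[g]$. We must show that its ring contains $B$. If $|x|>1$, then all $|E_\nu|>1$, because $F$ and $Y$ are embeddings. Since $d+1<n-1$, Lemma~\ref{lem:generic} gives $|g|>1$, which is false. Suppose that the step is not the first and that $|x|\leq1<|s|$. If $g$ contains $R$, then $|R|>1$; otherwise again all $|E_\nu|>1$. Both are impossible, so $B$ is finite over $V'[g]$.

Similarly, a nonzero vector in the kernel of $g$ modulo $t$ would make all $E_\nu$ nonzero. It would then impose $n-1$ independent equations on the variables $\lambda_\nu$ over a field of transcendence degree at most $d+1$. So $g$ is injective modulo $t$.

By Lemma~\ref{lem:conductor}, the conductor $\fc$ of $V'[g]$ in $B$ contains an element $1-tq$. This settles the first step. For the other steps we must find such an element not involving $s$.

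\emph{Reduction to a pair of points.} Suppose that there is none. Then a prime of $V'[x]$ contains $t$ and $\fc\cap V'[x]$, and hence contains $\mathfrak q\cap V'[x]$ for some minimal prime $\mathfrak q$ of $\fc$. Note that $t\notin\mathfrak q$. Let $L$ be an algebraic closure of the fraction field of $B/\mathfrak q$, and give it a valuation centred at that prime of $V'[x]$. The corresponding point $p\in L^{d+1}$ has $|x|\leq1$, and $|t|<1$. Since $1-tq(p)=0$, we have $|s|>1$.

As $p$ is a zero of $\fc$, there is a point $\tilde p\neq p$ with $g(\tilde p)=g(p)$, or a tangent vector $v\neq0$ with $dg_p(v)=0$. Accordingly put $\xi_\nu=E_\nu(\tilde p)-E_\nu(p)$ or $\xi_\nu=(dE_\nu)_p(v)$. Then
\begin{equation}\label{eq:partner}
 \lambda_\nu\xi_\nu=0\quad\text{for all $n-1$ indices $\nu$.}
\end{equation}

\emph{Tuples without $R$.} Here $g$ is defined over $K_1=K(\alpha,\beta)$ in the coordinates $p$. The vectors $\xi_\nu$ are nonzero, and are defined over a field of transcendence degree at most $2d+2$ over $K$ containing the coordinates of $p$. By \eqref{eq:partner}, the transcendence degree of $K_1(p)$ over $K_1$ is at most $2d+2-(n-1)\leq d-1$. However, $p'/s=w+x/s$ has the same residue as $w$. Its $d$ residues are algebraically independent over the residue field of $K_1$, a contradiction.

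\emph{Tuples containing $R$.} We shall find vectors $\xi_\nu'$, over a field of transcendence degree at most $d+2$ over $K(w)$, such that
\begin{equation}\label{eq:approx}
 |\xi_\nu-\xi_\nu'|<|\xi_\nu'|\quad\text{for all $\nu$.}
\end{equation}
Since $d+2<n-1$, Lemma~\ref{lem:generic} then contradicts \eqref{eq:partner}.

Put $\mu=\max(1,|t||s|^m)$. We use the following estimate. Let $\Theta$ be a polynomial map over $V_0$ of degree at most $m$, congruent modulo $t$ to a linear map $\Theta_1$. If $|a|,|a'|\leq c$ and $c\geq1$, then
\begin{equation}\label{eq:lip}
 |\Theta(a')-\Theta(a)-\Theta_1(a'-a)|\leq|t|\,c^{m-1}|a'-a|.
\end{equation}
The analogous bound holds for $d\Theta_a-\Theta_1$. We write $(\tilde x,\tilde s)$ for the second coordinates of $\tilde p$. The two coordinate systems define the same norm.

\emph{Case 1: $|\tilde x|>1$.} Let $p_0$ be the point with $(x,s)$-coordinates $(0,s)$, and put $\xi_\nu'=E_\nu(\tilde p)-E_\nu(p_0)$. These vectors are defined over $K(w)(s,\tilde x,\tilde s)$. For the types $A$ and $R$ we have $|\xi_\nu-\xi_\nu'|\leq1<|\xi_\nu|$, since $|F(\tilde x)|>1$. For the type $G$ we have $|\xi_\nu-\xi_\nu'|\leq\mu$ by \eqref{eq:lip}, and it remains to prove $|\xi_\nu|>\mu$.

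Suppose that $\mu>1$. If $|\tilde s|\geq|s|$, then $|t(\tilde s^m\tilde x-s^mx)|>\mu$. If $|\tilde s|<|s|$, then $|t(\tilde s^{m+1}-s^{m+1})|>\mu$. Suppose instead that $\mu=1$, so that $|Y(p)|\leq|s|$. If $|Y(\tilde p)-Y(p)|\leq1$, then \eqref{eq:lip} for $\psi^{-1}$ and $c=|s|$ gives $|\tilde p-p|\leq1$. This contradicts $|\tilde x|>1\geq|x|$. Thus \eqref{eq:approx} holds.

\emph{Case 2: $|\tilde x|\leq1$, or a tangent vector is given.} Let $v$ be $\tilde p-p$ or the tangent vector, with $(x,s)$-coordinates $(v_x,v_s)$. Equation \eqref{eq:partner} for $R$ gives $|v_s|\leq|v_x|$. Thus $|v|=|v_x|\neq0$, and in the first situation $|v|\leq1$. For the types $A$, $R$ and $G$ respectively, take for $\xi_\nu'$
\[
 j(v_x),\qquad (j(v_x),v_s),\qquad
 \bigl(j(v_x+v_sw)+v_se,\ \ ts^m(v_x,(m+1)v_s)\bigr),
\]
where the last block is written in $(x,s)$-coordinates. These vectors are defined over $K(w)(s,v_x,v_s)$, and have norms $|v|$, $|v|$ and $\mu|v|$. For the first two types, \eqref{eq:lip} gives $|\xi_\nu-\xi_\nu'|\leq|t||v|$. For the third, \eqref{eq:lip} and the binomial formula give
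\[
 |\xi_\nu-\xi_\nu'|\leq|t||s|^{m-1}|v|<\mu|v|.
\]
So \eqref{eq:approx} holds in this case too.
\end{proof}

\begin{proof}[Completion of the proof of Lemma~\ref{lem:move}]
Put $e'=e+j(w)$. Its $i$-th entry is a unit of $V'$, and it is not in the image of $j$ modulo $t$. Hence, with $\ell=-j_i/e_i'$, the map $j'(x)=j(x)+\ell(x)e'$ is a linear embedding with zero $i$-th component.

Let $b$ be the product of the elements given by Lemma~\ref{lem:needle} for all the steps, and put
\[
 \varepsilon=\ell\cdot\bigl(1-(1-b)^N\bigr).
\]
Then $\varepsilon\in bV'[x]$ and $\varepsilon\equiv\ell\pmod{t^N}$. Substitute $s=\varepsilon(x)$ in \eqref{eq:chain}, keeping $x$ fixed. Each tuple $g$ remains finite, and remains linear and injective modulo $t$. The algebra it generates contains $bV'[x]$, and so contains the increment. By Lemma~\ref{lem:conductor}(2), consecutive tuples are equivalent. The matrix with rows $\alpha_\nu$ lies in $\GL_n(V')$, and we obtain
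\[
 \psi(j(x))\approx\psi\bigl(j(x)+\varepsilon(x)e'\bigr).
\]
Choose a linear map $\pi$ with $\pi j=\id$ and $\pi e'=0$. The shear $\eta=y+(\varepsilon-\ell)(\pi y)\,e'$ lies in $\Gamma_N$, and the right side is $\psi\eta j'$.
\end{proof}

\section{Removing the denominators}

\begin{proposition}\label{prop:dvr}
Let $n\geq d+4$. An embedding $f:\Aff^d_V\to\Aff^n_V$ that is tamely rectifiable over $K$ and over $\kappa$ is tamely rectifiable over $V$.
\end{proposition}

\begin{proof}
Elementary automorphisms lift from $\kappa$ to $V$, so we may assume that $f\equiv\iota\pmod t$ and $f(0)=0$. Write $y=(x,z)$, where $z$ has $n-d$ entries. Let $f=\gamma\iota$ with $\gamma\in\TA_n(K)$.

\emph{Normalizing $\gamma$.} The Jacobian matrix $Df$ has a left inverse over $V[x]$, so its cokernel is free by the Quillen--Suslin theorem. Complete it to a matrix $(Df\mid B_0)\in\GL_n(V[x])$. By Suslin's theorem, $\GL_{n-d}(V[x])\to\GL_{n-d}(\kappa[x])$ is surjective. Hence we may assume that the lower square block of $B_0$ is the identity modulo $t$. Now
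\[
 \frac{\partial\gamma}{\partial z}(x,0)=(B_0+Df\cdot T)E,
\]
with $E\in\GL_{n-d}(K[x])$ and a matrix $T$ over $K[x]$. The map $(x,E^{-1}z)$ is tame over $K$, again by Suslin's theorem. Composing $\gamma$ with it, we may assume $E=1$. Fix $m\geq1$ such that $t^mT$ and $\gamma(x,t^mz)$ have coefficients in $V$.

\emph{Straightening modulo a power of $t$.} Let $M$ be a large integer, to be chosen in terms of $\gamma$ and $m$ only. There is $\delta\in\Gamma_1$ with
\[
 \delta f\equiv\iota\pmod{t^{M+1}},\qquad \delta(0)=0.
\]
Indeed, suppose that an embedding is congruent to $\iota+t^av(x)$ modulo $t^{a+1}$, with $a\geq1$. The field $v(x)-\bigl(\sum_{i\leq d}\partial v_i/\partial x_i\bigr)y_n\partial_n$ has divergence zero and equals $v$ for $z=0$. By Lemma~\ref{lem:split}(2), a product of shears in $\Gamma_a$ removes the term $t^av$. A final translation by a multiple of $t^{M+1}$ gives $\delta(0)=0$.

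Put $\omega=\delta\gamma$. Since $\omega(x,t^mz)$ is defined over $V$, the terms of degree $r$ in $z$ have coefficients in $t^{-mr}V[x]$. The term of degree zero is $\delta f$. The term of degree one has the matrix $(D\delta)(f)B_0+D(\delta f)T$, whose lower block is integral and is the identity modulo $t$. For
\[
 \Lambda=\diag(t^{a_1},\ldots,t^{a_d},t^M,\ldots,t^M),\qquad 0\leq a_i\leq M-m-1,
\]
put $\psi_\Lambda=\Lambda^{-1}\omega\Lambda$. If $M>2m$, these facts show that $\psi_\Lambda$ is defined over $V$ and is the identity modulo $t$. Its inverse is also defined over $V$, because $h\circ\psi_\Lambda\equiv h\pmod t$ for every $h\in V[y]$.

\emph{The smallest scale.} Let $\Lambda_*$ have all $a_i=M-m-1$. Both $\gamma$ and $\delta$ fix the origin. Each is therefore a product of shears with $q$ of order at least two at the origin, followed on the right by a linear map. For $\delta$ all these factors are defined over $V$. Thus $\omega$ is such a product, and the denominators of its shears divide a power $t^{m'}$ depending only on $\gamma$. Conjugation by $\Lambda_*$ makes the added term of each shear divisible by
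\[
 t^{2(M-m-1)-M-m'}.
\]
Choose $M>2m+m'+2$. Then all these shears lie in $\Gamma_1$. The remaining linear factor is the identity modulo $t$, and so $\psi_{\Lambda_*}\in\Gamma$.

\emph{Returning to the original scale.} Call $\Lambda$ \emph{good} if there is $N\geq1$ such that $\psi_\Lambda\eta j\approx\iota$ for all $\eta\in\Gamma_N$ and all linear embeddings $j$. We have just seen that $\Lambda_*$ is good. Suppose that $\Lambda$ and $\Lambda\Delta_i$ are both in the above range, and that $\Lambda\Delta_i$ is good with the integer $N$. Let $\eta\in\Gamma_{N+1}$ and let $j$ be linear. Lemma~\ref{lem:move}, applied to $\psi_\Lambda\eta$, gives
\[
 \psi_\Lambda\eta j\approx\psi_\Lambda\eta'j',\qquad \eta'\in\Gamma_{N+1},\quad \Delta_ij'=j'.
\]
Since $\Delta_i^{-1}\Gamma_{N+1}\Delta_i\subset\Gamma_N$, we have
\[
 \Delta_i^{-1}\psi_\Lambda\eta'j'=\psi_{\Lambda\Delta_i}(\Delta_i^{-1}\eta'\Delta_i)j'\approx\iota.
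\]
By Lemma~\ref{lem:scale}, $\psi_\Lambda\eta'j'\approx\iota$. Hence $\Lambda$ is good.

By descending induction, the matrix $\Lambda_0$ with all $a_i=0$ is good. In particular,
\[
 \Lambda_0^{-1}\delta f=\psi_{\Lambda_0}\iota\approx\iota.
\]
We pass from $\Lambda_0^{-1}\delta f$ to $\delta f$ by multiplying the last $n-d$ components by $t$, one factor at a time. Every intermediate tuple is congruent to $\iota$ modulo $t$. It is an embedding, because the components of $\delta f$ are $V$-multiples of its components. Lemma~\ref{lem:scale} applies at each step and gives $\delta f\approx\iota$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
We use induction on $d$, for all fields of characteristic zero at once. For $d=0$ a translation suffices. Let $d\geq1$. By Proposition~\ref{prop:common}, there are tame $\alpha$ and $\gamma$ with
\[
 \gamma f\alpha=(F,x_d).
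\]
Here $F$ is an embedding $\Aff^{d-1}_R\to\Aff^{n-1}_R$ over $R=k[x_d]$, of the same codimension as $f$.

We claim that $F\in\EA_{n-1}(R)\iota$. This is clear for $d=1$. For $d\geq2$, the induction hypothesis makes $F$ tamely rectifiable over the fraction field and over all residue fields of $R$. By Proposition~\ref{prop:dvr}, it is tamely rectifiable over each $R_{\mathfrak m}$. Since $n-1\geq5$, Proposition~\ref{prop:patch} proves the claim.

Replacing the parameter $x_d$ by $y_n$ embeds $\EA_{n-1}(R)$ in $\EA_n(k)$. After a permutation of coordinates we obtain $f\alpha=\gamma'\iota$ with $\gamma'$ tame. Therefore $f=\gamma'(\alpha^{-1}\times\id)\iota$.
\end{proof}

\section{Families and extension of isomorphisms}

\begin{corollary}
Let $R$ be $k[\lambda]$ or a discrete valuation ring containing $\QQ$. For $n\geq d+4$, every embedding $\Aff^d_R\to\Aff^n_R$ is tamely rectifiable over $R$.
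\end{corollary}

\begin{proof}
The case $d=0$ is trivial. Otherwise apply Theorem~\ref{thm:main} to the fibres, and then Propositions~\ref{prop:dvr} and~\ref{prop:patch}.
\end{proof}

\begin{corollary}
Let $X,X'\subset\Aff^n_k$ be closed subvarieties isomorphic to $\Aff^d_k$, where $n\geq d+4$. Every isomorphism $X\to X'$ extends to a tame automorphism of $\Aff^n_k$. The ideal of $X$ is generated by $n-d$ members of a tame coordinate system.
\end{corollary}

\begin{proof}
Let $f$ parametrize $X$, and let $\varphi$ be the isomorphism. By Theorem~\ref{thm:main}, $f=\gamma\iota$ and $\varphi f=\gamma'\iota$ with $\gamma,\gamma'$ tame. Then $\gamma'\gamma^{-1}$ extends $\varphi$, and the last $n-d$ components of $\gamma^{-1}$ generate the ideal of $X$.
\end{proof}

In particular, every automorphism of $\Aff^d_k$ is the restriction to $\Aff^d\times0$ of a tame automorphism of $\Aff^{d+4}_k$. Also, every hypersurface isomorphic to an affine space becomes rectifiable after three zero coordinates are adjoined.

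The hypothesis $n\geq d+4$ is used in the dimension counts of Lemmas~\ref{lem:gp} and~\ref{lem:needle}. These counts fail for $n=d+3$, and we do not know whether Theorem~\ref{thm:main} holds for all $d$ in that codimension.

\section{Use of AI}

The arguments and the text of this paper were produced by an AI system. The proofs use no computer calculation. They have not been refereed or formally verified.

\begin{thebibliography}{99}

\bibitem{AM} S.~S.~Abhyankar and T.~T.~Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem{Andersen} E.~Anders\'en, \emph{Volume-preserving automorphisms of $\mathbb C^n$}, Complex Variables Theory Appl. \textbf{14} (1990), 223--235.

\bibitem{Anick} D.~J.~Anick, \emph{Limits of tame automorphisms of $k[x_1,\ldots,x_N]$}, J. Algebra \textbf{82} (1983), 459--468.

\bibitem{AFKKZ} I.~Arzhantsev, H.~Flenner, S.~Kaliman, F.~Kutzschebauch and M.~Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. \textbf{162} (2013), 767--823.

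\bibitem{BEW} J.~Berson, A.~van den Essen and D.~Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. \textbf{230} (2012), 2176--2197.

\bibitem{Craighero} P.~C.~Craighero, \emph{A result on $m$-flats in $\Aff^n_k$}, Rend. Sem. Mat. Univ. Padova \textbf{75} (1986), 39--46.

\bibitem{FS} P.~Feller and I.~Stampfli, \emph{Holomorphically equivalent algebraic embeddings}, arXiv:1409.7319.

\bibitem{Hudson} J.~F.~P.~Hudson, \emph{Concordance, isotopy, and diffeotopy}, Ann. of Math. (2) \textbf{91} (1970), 425--448.

\bibitem{Jelonek} Z.~Jelonek, \emph{The extension of regular and rational embeddings}, Math. Ann. \textbf{277} (1987), 113--120.

\bibitem{Kaliman} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 325--334.

\bibitem{Kraft} H.~Kraft, \emph{Challenging problems on affine $n$-space}, S\'eminaire Bourbaki, Exp.~802, Ast\'erisque \textbf{237} (1996), 295--317.

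\bibitem{MS} A.~Miasnikov and I.~Shestakov, \emph{Tameness of the Anick automorphism and the Freudenburg--Moser-Jauslin involution}, arXiv preprint, 2026.

\bibitem{OpenAI} OpenAI, \emph{An explicit noncoordinate polynomial with affine three-space zero fibre}, preprint, 2026, github.com/openai/math.

\bibitem{Quillen} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem{Smith} M.~K.~Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58} (1989), 209--212.

\bibitem{Srinivas} V.~Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. \textbf{289} (1991), 125--132.

\bibitem{Suslin76} A.~A.~Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR \textbf{229} (1976), 1063--1066.

\bibitem{Suslin77} A.~A.~Suslin, \emph{On the structure of the special linear group over polynomial rings}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 235--252.

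\bibitem{Suzuki} M.~Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\mathbb C^2$}, J. Math. Soc. Japan \textbf{26} (1974), 241--257.

\bibitem{WW} M.~Wendt and T.~Wittich, \emph{Algebraic knots and their universal $K_2^{MW}$-coverings}, arXiv:2607.17716.

\bibitem{Zeeman} E.~C.~Zeeman, \emph{Unknotting combinatorial balls}, Ann. of Math. (2) \textbf{78} (1963), 501--526.

\bibitem{Zero} \emph{Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space}, preprint, arXiv:2612.48752.

\end{thebibliography}

\end{document}
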